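\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bigO}{\mathcal O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\allowdisplaybreaks

\begin{document}
\title{Asymptotics for the probability of a long frozen segment\\ in the six-vertex model and the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Korepin, Lukyanov, Nishiyama and Shiroishi conjectured that the emptiness formation probability of the critical XXZ chain behaves like $\mathsf A\,n^{-\gamma}\mathsf C^{-n^2}$, with explicit $\mathsf C$ and $\gamma$. We prove this for all anisotropies $0<\Delta\le1$, including the value of the exponent and the existence of a positive amplitude. For the Heisenberg antiferromagnet the exponent is $1/12$. This gives asymptotics through the term of order one for the logarithm of the probability of a long frozen segment in the interacting six-vertex model. The proof rests on an exact representation of this probability as a two-component Coulomb gas.
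\end{abstract}

\noindent{\small{\sc AMS Subject Classification (2020)}: 41A60, 60F10, 82B23.}

\noindent{\small{\sc Keywords}: Six-vertex model, emptiness formation probability, Coulomb gases, asymptotic analysis.}

\section{Introduction and main results}

\paragraph{Frozen segments in the six-vertex model.}
A six-vertex configuration is an orientation of the square lattice with two incoming edges at every vertex. The three pairs of allowed vertices have weights $a,b,c$, and we set $\Delta=(c^2-a^2-b^2)/(2ab)$. Consider an infinite cylinder of even circumference, with equally many up and down arrows in each row. The arrows in one row have the same law as the spins $\sigma_j^z$ in the ground state of the XXZ Hamiltonian
\[
\sum_j\big(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y+\Delta\,\sigma_j^z\sigma_{j+1}^z\big).
\]
The \emph{emptiness formation probability} $P(n)$ is the probability, in the limit of infinite circumference, that $n$ given consecutive arrows point up. At $\Delta=0$ the model is equivalent to domino tilings, and at $\Delta=1$ the chain is the Heisenberg antiferromagnet. In the critical regime $-1<\Delta\le1$ we write
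\[
\Delta=\cos\zeta,\qquad \zeta=\pi\nu,\qquad 0\le\nu<1 .
\]

\paragraph{Probability of a large frozen region.}
For domino tilings, such probabilities are known with high precision. Colomo and Pronko \cite{CP} found the leading term for a frozen rectangular corner of the Aztec diamond. Kitaev and Pronko \cite{KP} (for square corners) and Charlier and Claeys \cite{CC} (for rectangular ones) obtained the logarithmic and constant terms. For $P(n)$ at $\Delta=0$, the corresponding expansion follows from Widom's theorem on Toeplitz determinants \cite{Widom,STN}. All these results use determinantal structure.

For general $\Delta$, Korepin, Lukyanov, Nishiyama and Shiroishi \cite{KLNS} conjectured that
\begin{equation}\label{conj}
P(n)\sim\mathsf A\,n^{-\gamma}\,\mathsf C^{-n^2},\qquad n\to\infty,
\end{equation}
for some $\mathsf A>0$, where
\begin{equation}\label{Cgamma}
\gamma=\frac1{12}+\frac{\nu^2}{3(1-\nu)},\qquad
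\mathsf C=\frac{\Gamma(1/4)^2}{\pi\sqrt{2\pi}}\exp\Big(-\int_0^\infty\frac{e^{-t}\sinh^2(\nu t)}{\cosh(2\nu t)\sinh t}\,\frac{dt}t\Big).
\end{equation}
Besides $\Delta=0$, this is known at $\Delta=1/2$, where $2^{n^2}P(n)$ is the number of alternating sign matrices \cite{KMST1}. Kitanine, Maillet, Slavnov and Terras \cite{KMST2} derived $\mathsf C$ by a formal saddle point argument, and Crawford, Ng and Starr \cite{CNS} proved that $-\log P(n)$ has order $n^2$. The formula for $\gamma$ was supported in \cite{KLNS} by the two solvable points and by numerical computations. A related exponent was established by Bleher and Fokin \cite{BF} for the domain wall partition function, which is a Hankel determinant.

\paragraph{Statement of results.}
Our main result proves \eqref{conj} on the antiferromagnetic half of the critical regime. Its new content lies below the order $n^2$: the expansion of $\log P(n)$ has no linear term, its logarithmic term is the conjectured one, and the remainder converges.

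\begin{theorem}{\bf (Long frozen segment).}\label{thm:main}
Let $0<\Delta\le1$. There exist $\mathsf A\in(0,\infty)$ and $\delta>0$, depending on $\Delta$, such that as $n\to\infty$,
\[
\log P(n)=-n^2\log\mathsf C-\gamma\log n+\log\mathsf A+
\begin{cases}\bigO(n^{-\delta}),&0<\Delta<1,\\ \bigO\big((\log n)^{-1/8}\big),&\Delta=1,\end{cases}
\]
with $\mathsf C$ and $\gamma$ as in \eqref{Cgamma}. In particular, for the Heisenberg antiferromagnet,
\[
P(n)\sim\mathsf A\,n^{-1/12}\Big(\frac{\pi\sqrt{2\pi}}{\Gamma(1/4)^2}\Big)^{n^2}.
\]
\end{theorem}

The known multiple integrals for $P(n)$ have integrands that are not manifestly positive. We replace them by the following formula. Set
\[
s(x)=\frac{\sinh\zeta x}{\zeta},\qquad \varkappa=\frac{\sin\zeta}{\zeta},\qquad \omega(x)=\frac{\sinh\pi x}{\pi s(x)},
\]
with $s(x)=x$ and $\varkappa=1$ if $\zeta=0$.

\begin{theorem}{\bf (Coulomb gas identity).}\label{thm:gas}
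For $0<\Delta\le1$ and $n\ge1$,
\begin{equation}\label{gas}
P(n)=\frac1{n!\,(2\pi\varkappa)^n}\sum_{\epsilon\in\{\pm1\}^n}\int_{\R^n}\prod_{a=1}^n\frac{e^{\zeta(x_a+i\epsilon_a)}}{\omega(x_a)^n}\prod_{a<b}\omega(x_a-x_b)\prod_{\substack{a<b\\ \epsilon_a=\epsilon_b}}\frac{s(x_a-x_b)^2}{s(x_a-x_b)^2+\varkappa^2}\,dx .
\end{equation}
\end{theorem}

\begin{remark}
The only phase in \eqref{gas} depends on the total spin $\sum\epsilon_a$, and it is absent at $\Delta=1$. The particles are dense on $[-R,R]$ with $R=\frac2\pi\log n$. Once the leading term is removed, the free energy is proportional to the length of this interval. This is the origin of the power $n^{-\gamma}$.
\end{remark}

\begin{remark}
The integrals in \eqref{gas} diverge for $\Delta\le0$, and we do not prove \eqref{conj} for $-1<\Delta<0$. We also do not evaluate $\mathsf A$. Its numerical value at $\Delta=1$ is about $0.841$ \cite{KLNS}.
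\end{remark}

\paragraph{Outline.}
In Section \ref{sec:gas} we prove Theorem \ref{thm:gas} and view $\mathsf C^{n^2}P(n)$ as the partition function of a gas in a neutralizing background. Section \ref{sec:apriori} bounds the fluctuations of this gas. In Section \ref{sec:bulk} we show that, to all orders in $1/n$, the partition function is unchanged if the background is rearranged where it is dense, and that adding a unit of charge there only produces a phase. In Section \ref{sec:edges} we move the two edges of the background and obtain a differential identity in $R$, which yields Theorem \ref{thm:main}.

The iteration of loop equations in Section \ref{sec:bulk} is adapted from random matrix theory \cite{Joh,BG}; see \cite{ZW} for their formulation as Ward identities. The Fourier modes in Section \ref{sec:edges} play the role of the competing Fisher--Hartwig representations in \cite{DIK}.

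\section{Coulomb gas identity and background charge}\label{sec:gas}

Our only input from integrability is the multiple integral for $P(n)$. It was obtained in \cite{KIEU} for $\Delta=1$ and in \cite{JM} for $|\Delta|<1$, and derived from the Bethe ansatz in \cite{KMT}. The condensation of Bethe roots used there is proved in \cite{Koz}. We take the symmetrized form \cite[(2.1)--(2.2)]{KMST2}. After rescaling the variables by $\zeta$, it reads
\begin{equation}\label{JM}
P(n)=\frac{\pi^{n(n-1)/2}}{2^n\,n!}\int_{\R^n}D(y)\prod_{a>b}\frac{\sinh\pi(y_a-y_b)}{s(y_a-y_b+i)s(y_a-y_b-i)}\prod_a\Big(\frac{s(y_a+\frac i2)s(y_a-\frac i2)}{\cosh\pi y_a}\Big)^ndy,
\end{equation}
where
\[
D(y)=\lim_{w\to0}\ \prod_{j>k}\frac1{s(w_j-w_k)}\ \det\Big[\frac1{s(y_a-w_j+\frac i2)s(y_a-w_j-\frac i2)}\Big]_{a,j=1}^n .
\]

\subsection{Proof of Theorem \ref{thm:gas}}
We use the classical expansion of $D$ into Cauchy determinants, see e.g.\ \cite{War}. We have
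\[
\frac1{s(y+\frac i2)s(y-\frac i2)}=\frac i\varkappa\sum_{\epsilon=\pm1}\epsilon\,\frac{e^{\zeta(y+i\epsilon/2)}}{s(y+i\epsilon/2)} .
\]
Expanding each row and writing $z_a=y_a+i\epsilon_a/2$, we get
\[
D(y)=\Big(\frac i\varkappa\Big)^n(-1)^{n(n-1)/2}\sum_\epsilon\prod_a\frac{\epsilon_ae^{\zeta z_a}}{s(z_a)^n}\prod_{a>b}s(z_a-z_b).
\]
In the term indexed by $\epsilon$, shift the contours to $y_a=x_a+i\epsilon_a/2$. The one-body factor is $(s(y_a-i\epsilon_a/2)/\cosh\pi y_a)^n$, which is regular during the shift. If $\epsilon_a=1$ and $\epsilon_b=-1$, the pair factor is $\sinh\pi(y_a-y_b)/s(y_a-y_b-i)$, which is also regular. Pairs of equal sign meet no pole. Throughout the shift the integrand is $\bigO(e^{-(\pi-2\zeta)\sum|x_a|})$, so the shift is allowed.

On the new contours the one-body factor equals $(i\pi\epsilon_a\omega(x_a))^{-n}$. The pair factor equals $-\pi\omega$ for opposite signs and $\pi\omega s^2/(s^2+\varkappa^2)$ for equal signs. If $m$ of the $\epsilon_a$ are negative, the constant phases multiply to
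\[
i^{n-n^2}(-1)^{n(n-1)/2}(-1)^{m+nm+m(n-m)}=1 .
\]
Collecting the powers of $\pi$ gives \eqref{gas}. \qed

\subsection{The background charge}
Particles are points $\mathbf x=(x,\epsilon)$ of $\X=\R\times\{\pm1\}$. Their interaction is
\[
W(\mathbf x,\mathbf x')=U(x-x')+1_{\epsilon=\epsilon'}V(x-x'),\qquad U=-\log\omega,\qquad V=\log(1+\varkappa^2/s^2).
\]
A measure $g=(g_+,g_-)$ on $\X$ has a charge part $g_c=g_++g_-$ and a spin part $g_s=g_+-g_-$. For a function $u$ on $\X$ we write $u_\pm=u_c\pm u_s$. The bilinear pairing is then $\langle g,u\rangle=\int(g_cu_c+g_su_s)$, and $W$ acts on the two parts by convolution with $W_c=U+V/2$ and $W_s=V/2$.

Put $\hat f(k)=\int e^{-ikx}f(x)dx$ and $p=1/\nu$. For $k\ne0$ and $0\le y\le p$, the transform of $-\log|s(x+iy)|$ is $\pi\cosh((\frac p2-y)k)/(k\sinh\frac{pk}2)$. Hence
\begin{equation}\label{FT}
\hat W_s=\frac{2\pi\varsigma\sinh(k/2)}k,\qquad \hat W_c=\hat U\cosh k=\frac{\pi\varsigma\cosh k}{k\sinh(k/2)},\qquad \varsigma=\frac{\sinh((p-1)k/2)}{\sinh(pk/2)},
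\end{equation}
with $\varsigma=e^{-|k|/2}$ if $\nu=0$.

A \emph{background} is a smooth, rapidly decaying, complex density $\rho$ on $\X$ whose total mass $N$ is a positive integer. For $N$ particles let $\xi=\sum_a\delta_{\mathbf x_a}-\rho$ and
\[
H=\sum_{a<b}W(\mathbf x_a,\mathbf x_b)-\sum_aW\rho(\mathbf x_a)+\tfrac12\langle\rho,W\rho\rangle-\zeta\int x\,d\xi_c .
\]
For $0\le\theta\le\zeta$ and an observable $O$, define
\[
Z_\theta[\rho;O]=\frac1{N!\,(2\pi\varkappa)^N}\int_{\X^N}O\,e^{-H+i\theta\sum\epsilon_a},\qquad Z_\theta[\rho]=Z_\theta[\rho;1].
\]
The basic background is
\[
\rho^R_\pm=\frac\lambda2\,\sigma,\qquad \sigma(x)=\frac1{2\cosh(\pi x/2)},\qquad \lambda=e^{\pi R/2}.
\]
We have $W_c*\sigma=U$. Indeed, the second derivatives agree because $\hat\sigma=1/\cosh k$, and the difference vanishes at infinity. Moreover,
\[
-\frac12\int U\sigma=\int_0^\infty\frac{\varsigma\sinh(k/2)}{k\cosh k}\,dk=\log\mathsf C .
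\]
For the last equality, insert $\varsigma=e^{-k/2}-e^{-pk/2}\sinh(k/2)/\sinh(pk/2)$; the first term contributes $\sum_{j\ge0}(-1)^j\log\frac{2j+2}{2j+1}$, which gives the prefactor in \eqref{Cgamma}. Theorem \ref{thm:gas} therefore says that
\begin{equation}\label{PZ}
P(n)=\mathsf C^{-n^2}Z_\zeta[\rho^R]\qquad\text{for }\lambda=n .
\end{equation}

\paragraph{Notation.}
From now on $\zeta$ is fixed, $R$ is large, and all estimates are uniform in $\theta$. We write $\simeq$ for equality up to an error which is $\bigO(\lambda^{-J})$ for every $J$.

Let $\varphi(x)=e^{-x^2}/\sqrt\pi$, let $\phi^\epsilon$ be $\varphi$ placed on the line $\R\times\{\epsilon\}$, and let $\phi=(\phi^++\phi^-)/2$. For an integer $N=\lambda+\bigO(1)$ we set
\[
\rho^\circ=\rho^R+(N-\lambda)\phi .
\]
A \emph{direction} is a density $g$ with $\int g_c=0$. We identify it with the pair $(G,g_s)$, where $g_c=-G'$ and $G(\pm\infty)=0$. Let $\|g\|_r$ be the sum of the $L^1$ norms of the derivatives of $G$ and $g_s$ up to order $r$. We use the same notation for functions on $\R$ or $\R^2$. A background $\rho^\circ+g$ is \emph{admissible} if $G$, $g_s$ and each of their derivatives are $\bigO(1)$ in $L^\infty$ and $\bigO(R)$ in $L^1$.

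Introduce the potential $u=W\xi-\zeta x$ and the field $E=u_c'$. Then $\langle g,u\rangle=\int(GE+g_su_s)$ and
\begin{equation}\label{shift}
H[\rho+g]=H[\rho]-\langle g,u\rangle+\tfrac12\langle g,Wg\rangle .
\end{equation}
So the derivatives with respect to the background are
\begin{equation}\label{wick}
\partial_gZ_\theta=Z_\theta[\rho;\langle g,u\rangle],\qquad \partial_g\partial_hZ_\theta=Z_\theta[\rho;\langle g,u\rangle\langle h,u\rangle]-\langle g,Wh\rangle Z_\theta .
\end{equation}

\section{A priori estimates}\label{sec:apriori}

In this section $\|\cdot\|$ is the norm of $H^{-2}(\R)$. For $\xi=\sum\delta_{\mathbf x_a}-\rho^\circ$ put
\[
Q(x)=\xi_c((-\infty,x]),\qquad \Lambda^2=\|Q\|^2+\|\xi_s\|^2,\qquad \cN(x)=\#\{a:|x_a|>x\}.
\]
Testing $Q$ against a bump on $[x-1,x]$ and on its mirror image gives
\begin{equation}\label{outliers}
\int_R^\infty\cN(x)^2dx\le C(1+\Lambda^2).
\end{equation}

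\begin{proposition}\label{prop:apriori}
There are $c,C>0$ such that, for real admissible $\rho$,
\[
Z_0[\rho;e^{c\Lambda^2}]\le e^{CR},\qquad Z_0[\rho]\ge e^{-CR}.
\]
\end{proposition}

We first treat one component on an interval. For $\mu=\sum_{a=1}^m\delta_{x_a}-\varrho$ on $\R$, write $H_V(\mu)=\frac12\iint_{x\ne y}V(x-y)\,d\mu\,d\mu$.

\begin{lemma}\label{lem:one}
There are $\delta_0,C>0$ such that, for all large $b$ and all real smooth $\varrho$ supported in $[-b,b]$,
\[
\sum_{m\ge0}\frac1{m!\,(2\pi\varkappa)^m}\int_{[-b,b]^m}e^{-H_V(\mu)+\delta_0\|\mu\|^2}dx\le e^{Cb}.
\]
\end{lemma}

\begin{proof}
Let $v(k)=\hat V(k)-4\delta_0(1+k^2)^{-2}$. By \eqref{FT}, $\hat V/2\le v\le2\pi/|k|$ if $\delta_0$ is small. With $\ell=10b$ and sums over $k\in\frac{2\pi}\ell\mathbb Z$, define
\[
V_*(x)=\frac1\ell\sum_kv(k)e^{ikx},\qquad V_0(x)=-2\log\Big|2\sin\frac{\pi x}\ell\Big|=\frac1\ell\sum_{k\ne0}\frac{2\pi}{|k|}e^{ikx}.
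\]
For each of the kernels $V,V_*,V_0$, let $H^\flat$ be the energy to which we add, for every particle, half the value at $0$ of the kernel plus $2\log|x|$. Differences of these energies are full quadratic forms in $\mu$, and $\varkappa^{-m}e^{-H_V}=e^{-H_V^\flat}$.

By Poisson summation, $V_*$ is the inverse transform of $v$ plus a sum of translates. On $|x|\le3b$ this sum is $\bigO(b^{-2})$ together with its derivatives, so its quadratic form is $\bigO(b^{-1})\|\mu\|^2$. Hence $H_V^\flat-\delta_0\|\mu\|^2\ge H_{V_*}^\flat$.

For real $F\in H^{1/2}$ with mean zero on the circle, the Toeplitz determinants of $e^F$ increase to $\exp\sum_{j\ge1}j|F_j|^2$ \cite[Chapters 2 and 6]{Simon}. Applying this to $F=V_0*\varrho+f$, with $f$ real of mean zero, gives
\[
\frac1{m!\,(2\pi)^m}\int_{[-\ell/2,\ell/2]^m}e^{-H_{V_0}^\flat(\mu)+\langle\mu,f\rangle}dx\le e^{\frac12\langle f,V_0^{-1}f\rangle}.
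\]
Average over the centered Gaussian field $f$ with covariance $V_0-V_*+v(0)/\ell$. The $m$-th term in the lemma is then at most
\[
\exp\Big(-\frac{v(0)}{2\ell}\Big(m-\int\varrho\Big)^2\Big)\prod_{k>0}\frac{2\pi}{kv(k)} .
\]
The logarithm of $2\pi/(kv(k))$ is $\bigO(|\log k|)$ at $0$ and $\bigO(k^{-3})$ at infinity. The product is thus at most $e^{C\ell}$, and we can sum over $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
By \eqref{shift}, the energies of two real admissible backgrounds of equal mass differ by $\bigO(\sqrt R\Lambda+R)$. So it suffices to prove the upper bound for $\rho^\circ$ and then, by Cauchy--Schwarz, the lower bound for one admissible background of each mass.

\emph{Upper bound.} Let $j=\cN(2R)$, so that $Rj^2\le C(1+\Lambda^2)$. With $B=-U''$,
\[
H=H_U+H_V(\xi_+)+H_V(\xi_-),\qquad H_U=\tfrac12\langle Q,B*Q\rangle+\zeta\int Q .
\]
Here $\hat B>0$ and $\hat B(0)=2(\pi-\zeta)$.

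If $\zeta>0$ we must control $\int Q$. In that case $B$ decays exponentially. The function $w=Q1_{|x|>2R}$ has variation $\bigO(1+j)$, and it is integer valued up to $\bigO(\lambda e^{-\pi|x|/2})$. Therefore
\begin{gather*}
\int|w|\le\int w^2+C(1+j),\qquad \langle w,B*w\rangle\ge\hat B(0)\int w^2-C(1+j)^2,\\
|\langle Q-w,B*w\rangle|\le C(1+j)(1+j+\Lambda),\qquad \Big|\int(Q-w)\Big|\le C(\sqrt R\Lambda+1+j).
\end{gather*}
Since $\langle Q,B*Q\rangle\ge\langle w,B*w\rangle+2\langle Q-w,B*w\rangle$, these give
\[
\zeta\Big|\int Q\Big|\le\frac\zeta{2(\pi-\zeta)}\langle Q,B*Q\rangle+C\sqrt R(1+\Lambda)+CR^{-1/2}\Lambda^2 .
\]
The first coefficient is less than $\frac12$. Separating low and high frequencies, we also have $\Lambda^2\le C\langle Q,B*Q\rangle+C\sum_\pm\|\xi_\pm\|^2$. Thus, for $0\le\zeta<\pi/2$ and every small $\delta>0$,
\[
H_U\ge3\delta\Lambda^2-C\delta\sum_\pm\|\xi_\pm\|^2-C_\delta R .
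\]

Choose an integer $b\in[2R,2R+j+1]$ such that no particle has $b<|x_a|\le b+1$. Let $\xi_\pm^{\rm in}$ consist of the particles in $[-b,b]$, minus a smooth truncation of $\rho^\circ_\pm$ to $[-2R,2R]$. Since $V\ge0$ and $V$ is smooth across the gap,
\[
H_V(\xi_\pm)\ge H_V(\xi_\pm^{\rm in})-C(1+j)(1+\|\xi_\pm^{\rm in}\|),\qquad \|\xi_\pm-\xi_\pm^{\rm in}\|\le C(1+j).
\]
Fixing a small $\delta$ and using \eqref{outliers}, we obtain
\[
H-\delta\Lambda^2\ge\sum_\pm\big(H_V(\xi_\pm^{\rm in})-\delta_0\|\xi_\pm^{\rm in}\|^2\big)+cRj^2+c\sum_a(|x_a|-2R)_+-CR .
\]
Now $j$ is at least $b-2R-1$, and at least the number of particles outside $[-b,b]$. We integrate out the inner particles with Lemma \ref{lem:one}, then integrate over the outer ones and sum over $b$. This proves the upper bound.

\emph{Lower bound.} Take $\rho_\pm=m_\pm\sigma$ with integers $m_++m_-=N$ and $|m_+-m_-|\le1$, and keep only the configurations with $m_\pm$ particles on the two lines. Let $\vartheta=\pi\int_{-\infty}^x\sigma$. Let $\E_1$ be the expectation under which the two components are independent, with the $SO(2m_\pm)$ eigenangle laws
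\[
\frac2{m!}\prod_{a<b}(2\cos\vartheta_a-2\cos\vartheta_b)^2\prod_a\frac{d\vartheta_a}{2\pi}.
\]
Up to functions of one variable, $\log|\cos\vartheta(x)-\cos\vartheta(y)|$ equals $\log|\sinh\frac\pi2(x-y)|$. The second derivatives of $U$ and of $V+2\log|\sinh\frac{\pi x}2|$ have bounded, exponentially decaying Fourier transforms. Jensen's inequality gives
\[
\log Z_0[\rho]\ge-\log4+\E_1\sum_a\log(2\sin\vartheta_a)-C\sum_\pm\E_1\|Q_\pm\|^2,
\]
where $Q_\pm$ are the distribution functions of the particles minus $\rho_\pm$.

The one-point density is $\frac1\pi(m+\sum_{l=1}^{m-1}\cos2l\vartheta)$. So the first expectation is $\bigO(\log N)$, and $\E_1Q_\pm$ is bounded. The process is determinantal with a projection kernel which is $\bigO(1/|\vartheta-\vartheta'|)$. Hence
\[
\operatorname{Var}\sum_aF(x_a)\le C\iint\frac{(F(x)-F(y))^2}{\sinh^2\frac\pi4(x-y)}\,dx\,dy .
\]
It follows that $\E_1(e^{-|\cdot|}*Q_\pm)(x)^2$ is bounded in $x$. It decays exponentially in $|x|-R$, because $\E_1Q_\pm(x)^2\le C\lambda e^{-\pi|x|/2}$ for $|x|\ge R$. Thus $\E_1\|Q_\pm\|^2\le CR$.
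\end{proof}

In the probability measure defined by $Z_0[\rho]$, we therefore have $\E\Lambda^q\le C_qR^{q/2}$. For complex admissible $\rho$, the integral of the modulus of the integrand is
\[
\cM[\rho]=e^{\frac12\langle\im\rho,W\im\rho\rangle}Z_0[\re\rho]\le\lambda^C .
\]
Since $|\langle h,u\rangle|\le C(\Lambda+\sqrt R)\|h\|_4$, equation \eqref{shift} gives
\begin{equation}\label{basic}
|\partial_{h_1}\cdots\partial_{h_q}Z_\theta[\rho]|\le C_qR^{q/2}\cM[\rho]\prod_i\|h_i\|_4 .
\end{equation}

\section{Changing the background in the bulk}\label{sec:bulk}

\subsection{Ward identity}
We consider quadratic forms $K(u,u)$ in the pair $(E,u_s)$, with symmetric kernels on $\R^2$ for which all the norms $\|K\|_r$ are finite. Using the Green function of $(1-\partial^2)^r$ in each variable, such a kernel is a superposition of products $g\otimes h$, with total weight $\int\|g\|_r\|h\|_r\le C\|K\|_{4r}$. Estimates for $\partial_g\partial_hZ_\theta$ thus extend to the corresponding superposition $K(\partial,\partial)Z_\theta$. By \eqref{wick},
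\begin{equation}\label{wick2}
Z_\theta[\rho;K(u,u)]=K(\partial,\partial)Z_\theta+\operatorname{tr}(KW)Z_\theta ,
\end{equation}
where $\operatorname{tr}(KW)$ is the superposition of the numbers $\langle g,Wh\rangle$.

Define $L_s$ and $L_c$ by $\hat L_s=1/\hat W_s$ and $\hat L_c=1/(k^2\hat W_c)$. Then
\begin{equation}\label{inverse}
\xi_s=L_s*u_s,\qquad \xi_c=-L_c'*E,\qquad \hat L_s(0)=2\hat L_c(0)=\frac1{\pi-\zeta}.
\end{equation}
Let $\mathsf H={\rm p.v.}\,(2\pi\sinh\frac{\pi x}2)^{-1}$, whose transform is $-\frac i\pi\tanh k$. By \eqref{FT},
\[
L_s=\mathsf H'+r_s,\qquad -L_c'=\mathsf H+r_c,
\]
where $r_s$, $r_c$ and all their derivatives are integrable. At infinity, $L_s'$, $L_c'$ and their derivatives are $\bigO(e^{-c|x|})$ if $\nu>0$, because the symbols are analytic in a strip. They are $\bigO(|x|^{-3})$ if $\nu=0$, because the symbols are smooth functions of $|k|$.

\begin{lemma}\label{lem:ward}
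\begin{enumerate}
\item For smooth compactly supported $\chi=(\chi_+,\chi_-)$, there is a form $K_\chi$, independent of $\rho$, such that
\[
\partial_{(\chi\rho)'}Z_\theta=K_\chi(\partial,\partial)Z_\theta .
\]
It satisfies $\|K_\chi\|_r\le C\|\chi\|_{r+4}$, and $K_\chi(u,u)=0$ if $E=u_s'=0$ near the support of $\chi$.
\item Let $\chi_+=\chi_-=\chi$ be smooth, with $\chi(x)=\sgn x$ for $|x|\ge1$. Then
\[
\partial_{(\chi\rho)'}Z_\theta=K(\partial,\partial)Z_\theta+\frac\pi2\gamma_0Z_\theta,\qquad \gamma_0=\frac1{12}-\frac{5\nu^2}{3(1-\nu)},
\]
where $K(u,u)=K_c(E,E)+K_s(u_s,u_s)$ has the kernels
\begin{align*}
K_c(x,y)&=-\tfrac12(\chi(x)-\chi(y))L_c'(x-y),\\
K_s(x,y)&=-\tfrac12(\chi(x)-\chi(y))L_s'(x-y)-\tfrac12(\chi'(x)+\chi'(y))L_s(x-y).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $T=(\chi(\mathbf x)-\chi(\mathbf y))\partial_xW(\mathbf x,\mathbf y)$ is smooth and equals $-2\chi'$ on the diagonal. Substituting $\sum\delta_{\mathbf x_a}=\rho+\xi$, we find
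\[
\sum_a\big(\chi(\mathbf x_a)\partial_{x_a}H-\chi'(\mathbf x_a)\big)=\mathcal T-\langle(\chi\rho)',u\rangle,\qquad \mathcal T=\frac12\iint T\,d\xi\,d\xi-\zeta\langle\xi,\chi\rangle .
\]
The left side integrates to zero against $e^{-H}$, so $\partial_{(\chi\rho)'}Z_\theta=Z_\theta[\rho;\mathcal T]$. To express $\mathcal T$ through $u$ we may mollify $\xi$, and for smooth $\xi$ we have $\mathcal T=\langle\xi,\chi u'\rangle$.

In the first case, \eqref{inverse} gives
\[
\mathcal T=\frac14\sum_\pm\iint\frac{\chi_\pm(x)-\chi_\pm(y)}{2\pi\sinh\frac\pi2(x-y)}\,u_\pm'(x)u_\pm'(y)\,dx\,dy+\frac12\sum_\pm\int\chi_\pm u_\pm'\,(r_c*E\pm r_s*u_s).
\]
With $u_\pm'=E\pm u_s'$, integration by parts turns this into a form $K_\chi$ with the stated properties. The functional $\chi\mapsto\operatorname{tr}(K_\chi W)$ is translation invariant, hence a combination of $\int\chi_\pm$. It is also invariant under $\chi\mapsto-\chi(-\,\cdot)$, so it vanishes. Now apply \eqref{wick2}.

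In the second case, the decompositions of $L_s$ and $L_c'$ show that $K_c$ and $K_s$ are smooth, and the decay of these kernels makes all norms finite. We have
\begin{equation}\label{marginal}
\iint K_c=\hat L_c(0),\qquad \int K_s(x,y)\,dy=-\tfrac12\hat L_s(0)\chi'(x).
\end{equation}
Insert \eqref{inverse} in $\mathcal T=\int\chi(\xi_cE+\xi_su_s')$ and symmetrize in the decaying functions $E+\zeta$ and $u_s$. This gives $\mathcal T=K(u,u)-\zeta^2\hat L_c(0)$.

The functions $x\mapsto\int K_s(x+y,y)dy$ and $x\mapsto\int K_c(x+y,y)dy$ have transforms $k\hat L_s'-\hat L_s$ and $k\hat L_c'+\hat L_c$, where the primes now denote derivatives in $k$. Therefore
\[
\operatorname{tr}(KW)=\int_\R k\,\partial_k\log(\hat L_s\hat L_c)\frac{dk}{2\pi}=\frac1\pi\int_0^\infty\log(2\varsigma^2\cosh k)\,dk=\frac\pi{24}-\frac{\pi\nu^2}{3(1-\nu)} .
\]
In the last step we used $2\varsigma^2\cosh k=(1+e^{-2k})(1-e^{-(p-1)k})^2(1-e^{-pk})^{-2}$. Subtracting $\zeta^2\hat L_c(0)=\frac{\pi\nu^2}{2(1-\nu)}$ gives $\frac\pi2\gamma_0$.
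\end{proof}

\subsection{Rearranging the background}
Call a direction \emph{$b$-local} if $G$ and $g_s$ are supported in $[-b,b]$ and $\int g_s=0$.

\begin{proposition}\label{prop:local}
Let $1\le b\le R-\sqrt R+\bigO(1)$ and $d=e^{\pi(R-b)/2}$. For all $J,q\ge0$ there are $C,r$ such that, for admissible $\rho$, $b$-local $g$ and arbitrary directions $h_i$,
\[
|\partial_g\partial_{h_1}\cdots\partial_{h_q}Z_\theta[\rho]|\le CR^Cd^{-J}\cM[\rho]\,\|g\|_r\prod_i\|h_i\|_r .
\]
\end{proposition}

\begin{proof}
We use induction on $J$, for all $q$ at once. The case $J=0$ is \eqref{basic}.

Put $\chi_\pm=\rho_\pm^{-1}\int_{-\infty}^xg_\pm$. It is supported in $[-b,b]$, where $|\rho_\pm|\ge cd$. So $(\chi\rho)'=g$ and $\|\chi\|_r\le CRd^{-1}\|g\|_r$. Differentiating part 1 of Lemma \ref{lem:ward} with $\chi$ fixed gives
\begin{equation}\label{iterate}
\partial_g\prod_i\partial_{h_i}Z_\theta=K_\chi(\partial,\partial)\prod_i\partial_{h_i}Z_\theta-\sum_l\partial_{(\chi h_l)'}\prod_{i\ne l}\partial_{h_i}Z_\theta .
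\end{equation}
The directions $(\chi h_l)'$ are $b$-local.

To treat $K_\chi$, let $\eta$ be a smooth cutoff equal to $1$ on $[-b-1,b+1]$ and supported in $[-b-2,b+2]$. Let $\psi_0$ be a bump of mass one in $[-1,1]$, and set
\begin{equation}\label{Pi}
\Pi(G,g_s)=\Big(\eta G,\ \eta g_s-\psi_0\int\eta g_s\Big).
\end{equation}
The range of $\Pi$ consists of $(b+2)$-local directions. The transpose of $1-\Pi$ is
\begin{equation}\label{PiT}
(E,u_s)\mapsto\big((1-\eta)E,\ \bar u+(1-\eta)(u_s-\bar u)\big),\qquad \bar u=\int\psi_0u_s .
\end{equation}
The form $K_\chi$ vanishes on such pairs, so $K_\chi=(\Pi\otimes1)K_\chi+((1-\Pi)\otimes\Pi)K_\chi$. Every term on the right of \eqref{iterate} thus contains a $(b+2)$-local direction and is linear in $\chi$. The induction hypothesis applies, and $\chi$ supplies one more factor $d^{-1}$.
\end{proof}

In particular, if $b\le(1-\varepsilon)R$ with $\varepsilon>0$ fixed, admissible backgrounds which differ by a $b$-local direction have the same $Z_\theta$ up to $\simeq$. Below, some directions are local only up to Gaussian tails of size $e^{-cR^2}$. By \eqref{basic} these tails can be discarded.

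\subsection{Adding a particle}
Fix a small $\varepsilon>0$ and let $b_0=(1-\varepsilon)R+\bigO(1)$. Let $\psi$ be the direction with
\[
\psi_c=0,\qquad \psi_s=\frac1{2b_0}1_{[-b_0,b_0]}*\varphi .
\]
It spreads one unit of spin over most of the dense region. Since $W_s\ge0$,
\begin{equation}\label{psi}
\langle\psi,W\psi\rangle\le\frac{\pi-\zeta}{2b_0}.
\end{equation}

\begin{proposition}\label{prop:add}
Let $\rho=\rho^\circ+t\psi$ with $\re t=\bigO(1)$ and $\im t=\bigO(R)$. For $\epsilon=\pm1$,
\[
Z_\theta[\rho+\phi^\epsilon]\simeq e^{i\epsilon\theta}Z_\theta[\rho].
\]
\end{proposition}

\begin{proof}
For $z\notin\R$, place on the line $\epsilon$ the density
\[
g_z(x)=\frac1{2\pi i}\,\frac{e^{-(x-z)^2}}{x-z}.
\]
Its mass is $\frac12\sgn\im z$. With $\tilde\rho=\rho+\frac12\phi^\epsilon$, the background $\tilde\rho+g_z$ has mass $N+1$ if $\im z>0$ and mass $N$ if $\im z<0$. We need three facts.
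\begin{itemize}
\item[(i)] If $f$ is analytic in a strip around $\R$, the continuation of $\langle g_z,f\rangle$ from above to $\im z<0$ is $\langle g_z,f\rangle+f(z)$.
\item[(ii)] The number $\langle g_z,Wg_z\rangle$ does not depend on $z$. Indeed, it is analytic, invariant under real translations, and even, because $g_{-z}(-x)=-g_z(x)$.
\item[(iii)] The continuation of $e^{Wg_z(x,\epsilon)}$ from above has a simple pole at $z=x$ with residue $i\varkappa$.
\end{itemize}
To see (iii), write $Wg_z(x,\epsilon)=F(w)$ with $w=x-z$, and $U+V=-2\log|w|+W_0(w)$. The function $W_0$ is analytic for $|\im w|<1$, and $W_0(0)=2\log\varkappa$. By Plemelj's formula, $F(w)+\log(iw)$ for $\im w<0$ and $F(w)-\log(-iw)+W_0(w)$ for $\im w>0$ form one analytic function. Since $F$ is odd, its value at $0$ is $W_0(0)/2$. This proves (iii).

Fix a configuration of $N+1$ distinct particles, and let $I(z)$ be the integrand $e^{-H+i\theta\sum\epsilon_a}$ for the background $\tilde\rho+g_z$, $\im z>0$. By (i) and (ii), its continuation to $\im z<0$ is the same expression multiplied by
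\begin{equation}\label{extra}
\exp\Big(\sum_aW(\mathbf z,\mathbf x_a)-W\tilde\rho(\mathbf z)-\zeta z\Big),\qquad \mathbf z=(z,\epsilon),
\end{equation}
where $W\tilde\rho$ is continued from the real line. At $\mathbf z=\mathbf x_a$, the factor \eqref{extra} cancels the interaction of particle $a$ with the other particles, with $\tilde\rho$ and with the linear field.

Integrate $\varphi(z)I(z)$ over $\R+\frac i2$ and move the line to $\R-\frac i2$. By (iii), the pole at $x_a$ contributes $2\pi\varkappa\,e^{i\epsilon\theta}\varphi(x_a)$ times the integrand of the other $N$ particles in the background $\tilde\rho+g_{x_a-i0}$. This last integrand is analytic for $x_a$ in the closed lower half-plane. Integrating over the configuration, we obtain
\begin{equation}\label{res}
\int_{\R+i/2}\varphi(z)Z_\theta[\tilde\rho+g_z]\,dz=e^{i\epsilon\theta}\int_{\R-i/2}\varphi(z)Z_\theta[\tilde\rho+g_z]\,dz+\mathcal R,
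\end{equation}
where $\mathcal R$ is the contribution of $\varphi I$ on $\R-\frac i2$.

For $z=x-\frac i2$ we have
\[
\re W\rho^R(\mathbf z)-\langle\rho^R,\re W(\mathbf z,\cdot)\rangle=2\pi\int_0^{1/2}\re\rho^R_\epsilon(x-iy)\,dy\ge c\lambda\sigma(x).
\]
The equality holds because, with $\frac12$ replaced by $-\im z$, both sides are harmonic and have the same Cauchy data on $\R$. Compare $|I(z)|$ with $e^{-H[\rho^\circ+\phi]}$. The logarithm of their ratio is minus the expression above, plus $\bigO(R+|x|)$, plus a linear statistic $\langle\xi,f\rangle$ with $\|f_c'\|_{H^2}^2+\|f_s\|_{H^2}^2\le C(1+|x|)$. By Proposition \ref{prop:apriori},
\[
|\mathcal R|\le\int_\R e^{-x^2+C(R+|x|)-c\lambda\sigma(x)}dx\simeq0 .
\]
In the same way $|Z_\theta[\tilde\rho+g_z]|\le e^{C(R+|z|)}$ on both lines, so we may restrict \eqref{res} to $|\re z|\le R/2$. There Proposition \ref{prop:local} gives $Z_\theta[\tilde\rho+g_z]\simeq Z_\theta[\rho+\phi^\epsilon]$ on the upper line and $Z_\theta[\tilde\rho+g_z]\simeq Z_\theta[\rho]$ on the lower line. Since $\varphi$ has integral one on both lines, the result follows.
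\end{proof}

\section{Moving the edges}\label{sec:edges}

We now let $R$ vary continuously. On each interval $N\le\lambda\le N+1$ we keep $N$ and $b_0=(1-\varepsilon)\frac2\pi\log N$ fixed, and we write
\[
Y_N(R,t)=Z_\theta[\rho^R+(N-\lambda)\phi+t\psi],\qquad \cZ=Z_0[\rho^\circ],\qquad \beta=\frac2{\pi(\pi-\zeta)} .
\]
Note that $\gamma_0+\beta\zeta^2=\gamma$.

\subsection{The dominant Fourier mode}
Let $f_N(t)=e^{-i\theta t}Y_N(R,t)$. Up to Gaussian tails, $\phi^\pm-\phi\mp\psi$ is $(1-\frac\varepsilon2)R$-local. Propositions \ref{prop:local} and \ref{prop:add} therefore give, with the same $\psi$ on both sides,
\begin{equation}\label{period}
f_{N+1}(t\pm1)\simeq f_N(t),\qquad\text{hence}\qquad f_N(t+2)\simeq f_N(t),
\end{equation}
for $\re t=\bigO(1)$ and $\im t=\bigO(R)$.

At the background $\rho^\circ$ we have $|\langle\psi,u\rangle|\le C\Lambda R^{-1/2}$, and this variable has bounded exponential moments. With \eqref{psi} and $y=\im t$, we get
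\[
|e^{-i\theta t}|\,\cM[\rho^\circ+t\psi]\le C\cZ\exp\Big(\theta y+\frac{(\pi-\zeta)y^2}{4b_0}\Big).
\]
For $k\in\{-1,0,1\}$, let $I_k$ be the segment $[-1,1]-2ib_0(\theta+\pi k)/(\pi-\zeta)$. On it,
\begin{equation}\label{saddle}
|e^{-i(\theta+\pi k)t}|\,\cM[\rho^\circ+t\psi]\le C\cZ\lambda^{-(1-\varepsilon)\beta(\theta+\pi k)^2}.
\end{equation}
Define
\[
c_\theta(R)=\frac12\int_{I_0}f_N(t)\,dt .
\]
By \eqref{period}, $I_0$ may be replaced by $[-1,1]$ up to $\simeq$. For bounded $t$, the choice of $b_0$ is immaterial by Proposition \ref{prop:local}. So \eqref{period} also shows that the jumps of $c_\theta$ at integer $\lambda$ are $\simeq0$.

For $|t_0|\le\frac12$, Cauchy's formula and \eqref{period} give
\[
f_N(t_0)\simeq c_\theta+\frac12\int_{I_1}\frac{f_N(t)\,dt}{e^{i\pi(t-t_0)}-1}+\frac12\int_{I_{-1}}\frac{f_N(t)\,dt}{e^{-i\pi(t-t_0)}-1}.
\]
With \eqref{saddle}, we conclude that
\begin{equation}\label{mode}
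f_N(t_0)=c_\theta(R)+\bigO\big(\cZ\lambda^{-(1-\varepsilon)\beta(\pi-\theta)^2}\big),\qquad |t_0|\le\tfrac12 .
\end{equation}

\subsection{Differential identity}
Let $b=(1-\frac\varepsilon2)R$ if $\nu>0$ and $b=R-\sqrt R$ if $\nu=0$. Take $\eta$ as in \eqref{Pi}, put $\bar u=\langle\psi,u\rangle$, and define the form
\begin{multline*}
K^{\rm far}(u,u)=-2\iint_{y<0<x}(1-\eta(x))(1-\eta(y))\Big(L_c'(x-y)E(x)E(y)\\
+L_s'(x-y)(u_s(x)-\bar u)(u_s(y)-\bar u)\Big)dx\,dy .
\end{multline*}
It describes the force which the two edges exert on each other.

\begin{proposition}\label{prop:ode}
For $\rho=\rho^\circ+t\psi$ as in Proposition \ref{prop:add},
\[
\partial_RY_N=-\frac\pi2\gamma_0Y_N+\frac1{\pi-\zeta}\partial_t^2Y_N-K^{\rm far}(\partial,\partial)Z_\theta[\rho]+\mathcal E,
\]
where $|\mathcal E|\le C\lambda^{-1/3}\cM[\rho]$ if $\nu>0$, and $|\mathcal E|\le CR^{-2}\cM[\rho]$ if $\nu=0$.
\end{proposition}

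\begin{proof}
Take $\chi$ as in part 2 of Lemma \ref{lem:ward}. For $|x|\ge1$,
\[
\partial_R\rho^R+(\chi\rho^R)'=\tfrac\pi2\big(1-\tanh\tfrac{\pi|x|}2\big)\rho^R=\bigO(\lambda e^{-3\pi|x|/2}).
\]
So $\partial_R\rho+(\chi\rho)'$ is the sum of a $(1-\frac\varepsilon2)R$-local direction with norms $\bigO(\lambda)$ and a direction with norms $\bigO(\lambda^{-1/2})$. By Proposition \ref{prop:local} and \eqref{basic}, we may replace $\partial_RY_N$ by $-\partial_{(\chi\rho)'}Z_\theta$, which is given by Lemma \ref{lem:ward}.

Define $\Pi$ by \eqref{Pi} with $\psi_s$ in place of $\psi_0$. By Proposition \ref{prop:local}, we may replace $K$ by $(1-\Pi)^{\otimes2}K$. By \eqref{PiT} and \eqref{marginal}, this form equals $-\hat L_s(0)\bar u^2+K^{\rm far}(u,u)$. Finally, the form $\bar u^2$ corresponds to $\partial_t^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for $0<\Delta<1$}
Here $L_s'$ and $L_c'$ decay exponentially. So $\|K^{\rm far}\|_r\le C_r\lambda^{-3\delta}$ for some $\delta\in(0,\frac19)$ independent of $\varepsilon$. Multiply Proposition \ref{prop:ode} by $e^{-i\theta t}$ and integrate over $I_0$. By \eqref{period}, integration by parts replaces $\partial_t^2$ with $-\theta^2$. Using \eqref{basic} and \eqref{saddle}, and taking $\varepsilon$ small, we get
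\begin{equation}\label{ode}
c_\theta'(R)=-\frac\pi2(\gamma_0+\beta\theta^2)\,c_\theta(R)+\bigO\big(\cZ\lambda^{-\beta\theta^2-\delta}\big).
\end{equation}
For $\theta=0$, \eqref{mode} gives $c_0=\cZ(1+\bigO(\lambda^{-1}))>0$. We can divide \eqref{ode} by $c_0$ and integrate, which gives $\cZ=A(0)\lambda^{-\gamma_0}(1+\bigO(\lambda^{-\delta}))$ with $A(0)>0$.

Insert this in \eqref{ode} and integrate for general $\theta$. Since $\theta\le\zeta<\frac\pi2$, the error in \eqref{mode} is of lower order if $\varepsilon$ is small. After decreasing $\delta$, we obtain for $\lambda=n$
\begin{equation}\label{Ztheta}
Z_\theta[\rho^R]=n^{-\gamma_0-\beta\theta^2}\big(A(\theta)+\bigO(n^{-\delta})\big),
\end{equation}
uniformly for $0\le\theta\le\zeta$. In particular $A$ is continuous. By \eqref{PZ}, it remains to show that $A(\zeta)>0$.

We have $Z_\theta[\rho^R]/Z_0[\rho^R]=\E\,w_\theta$, where $w_\theta$ is the conditional expectation of $e^{i\theta\sum\epsilon_a}$ given the positions. The matrix $S_{ab}=s(i)/s(x_a-x_b+i)$ is Hermitian. By Cauchy's determinant, its principal minors are the products of $s^2/(s^2+\varkappa^2)$ in \eqref{gas}, so it is positive definite for distinct positions. Given the positions, the number of positive spins has a generating function proportional to
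\[
\sum_{I\subset\{1,\dots,n\}}z^{|I|}\det S_I\det S_{I^c}.
\]
Borcea and Br\"and\'en \cite{BB} proved that $\sum_Iz^{|I|}\det S_I\det\tilde S_{I^c}$ has only real zeros if $S$ is positive definite and $\tilde S$ is Hermitian. Our polynomial is palindromic with positive coefficients, so its zeros $-r_1,\dots,-r_n$ are negative. With $\tau_l=4r_l/(1+r_l)^2\in(0,1]$, for $0\le\theta<\frac\pi2$,
\[
w_\theta=\prod_l(1-\tau_l\sin^2\theta)^{1/2}>0,\qquad -\log w_\theta=\frac12\sum_l\int_{1-\tau_l}^1\frac{\tan^2\theta}{1+v\tan^2\theta}\,dv .
\]
For $0<\theta'<\theta$ and $\kappa=\tan^2\theta/\tan^2\theta'$, this gives $w_\theta\ge w_{\theta'}^\kappa$. By Jensen's inequality,
\begin{equation}\label{jensen}
\E\,w_\theta\ge(\E\,w_{\theta'})^\kappa .
\end{equation}
Suppose that $A$ has a first zero $\theta\in(0,\zeta]$. By \eqref{Ztheta}, the left side of \eqref{jensen} is $\bigO(n^{-\beta\theta^2-\delta})$, while the right side is at least $c\,n^{-\kappa\beta\theta'^2}$. This is impossible for $\theta'$ close to $\theta$. Hence $\mathsf A=A(\zeta)>0$. \qed

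\subsection{Proof of Theorem \ref{thm:main} for $\Delta=1$}
Now $\zeta=\theta=0$, so $e^{-H}$ is a positive weight, but the force between the edges decays only algebraically. We work at $t=0$ and write $\E$ for the expectation in the background $\rho^\circ$.

Since $\beta\pi^2=2$, \eqref{mode} shows that $\partial_t^2Y_N(R,0)$ and the jumps of $\cZ$ at integer $\lambda$ are $\bigO(\lambda^{-3/2}\cZ)$. The relative jumps are thus summable. We will prove that
\begin{equation}\label{goal}
|K^{\rm far}(\partial,\partial)Z_0[\rho^\circ]|\le CR^{-9/8}\cZ .
\end{equation}
Proposition \ref{prop:ode} then gives $\partial_R\log\cZ=-\frac\pi{24}+\bigO(R^{-9/8})$, and the theorem follows by integration and \eqref{PZ}.

\paragraph{Particles beyond the edges.}
Let $b'=R+\sqrt R$, $b''=R+\frac12\sqrt R$ and $j=\cN(b'')$. By \eqref{outliers}, $j\le CR^{-1/4}(1+\Lambda)$. For $\chi(x)=(x-b')_+$, integration by parts gives
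\[
\E\sum_a\chi(x_a)\partial_{x_a}H=\E\sum_a\chi'(x_a)\le\E j .
\]
Write $\partial_xW=-\pi\sgn(x-y)+W_1(x-y)$. Then $|W_1(x)|\le C/|x|$. At infinity, its spin part and its derivative are $\bigO(x^{-2})$, together with their derivatives. We estimate the contributions to $\sum_a\chi(x_a)\partial_{x_a}H$ as follows.
\begin{itemize}
\item By neutrality, the sign term gives $\pi\int_{b'}^\infty\#\{a:x_a>x\}^2dx+\bigO(j)$.
\item In the term with $W_1$, split $\xi$ by a smooth cutoff on $[b'',b''+1]$. The right part gives $\bigO(j^2+j)$, since $(\chi(x)-\chi(y))W_1(x-y)$ is bounded.
\item The left part exerts on $x_a>b'$ a force $\bigO(\Lambda/(x_a-b''))$, and so gives $\bigO(j\Lambda)$.
\end{itemize}
The same holds at the other edge. Hence $\mathcal I=\int_{b'}^\infty\cN(x)\,dx$ satisfies $\E\mathcal I\le C\,\E(j+j^2+j\Lambda)\le CR^{3/4}$. Also $\mathcal I\le C(1+\Lambda^2)$, and $\Lambda^2$ has an exponential tail beyond $CR$. Therefore
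\begin{equation}\label{I2}
\E\mathcal I^2\le CR^{7/4}.
\end{equation}

\paragraph{The force between the edges.}
Let $\tilde E=(1-\partial^2)^{-3}E$, $\tilde u=(1-\partial^2)^{-3}u_s$ and
\[
\Sigma=\int_{|x|>b}(|\tilde E|+|\tilde u|)\,dx .
\]
By \eqref{FT}, $\tilde E$ and $\tilde u$ are convolutions of kernels of size $\bigO((1+x^2)^{-1})$ with $F_c=(1-\partial^2)^{-1}Q$ and $F_s=(1-\partial^2)^{-1}\xi_s$. These two functions have $L^2$ norm at most $\Lambda$. We use Cauchy--Schwarz for $|y|\le b'+1$ and count particles beyond. This gives
\[
\Sigma\le C\int_\R\frac{|F_c(y)|+|F_s(y)|}{1+(b-|y|)_+}\,dy\le C\big(R^{1/4}\Lambda+\mathcal I+j+1\big).
\]
By \eqref{I2}, $\E\Sigma^2\le CR^{7/4}$. Recall also that $\E\bar u^2\le C$.

Expand the product $(u_s(x)-\bar u)(u_s(y)-\bar u)$ in $K^{\rm far}$. The term in $\bar u^2$ contributes a bounded multiple of $\partial_t^2Y_N(R,0)$. For the other terms we use \eqref{wick2} and move the operators $(1-\partial^2)^3$ onto the kernels. The terms without $\bar u$ have kernels $\bigO(R^{-3})$ on $|x|,|y|>b$. The terms linear in $\bar u$ have, after one integration, kernels $\bigO(R^{-2})$ on $|x|>b$. Their traces against $W$ are $\bigO(R^{-2})$, because $W_s$ is integrable and $W_s$ and $W_c''$ are $\bigO(x^{-2})$ at infinity. Altogether,
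\[
|K^{\rm far}(\partial,\partial)Z_0[\rho^\circ]|\le C\cZ\big(R^{-3}\,\E\Sigma^2+R^{-2}\,\E|\bar u\Sigma|+R^{-2}\big)\le CR^{-9/8}\cZ .
\]
This is \eqref{goal}, and the proof of Theorem \ref{thm:main} is complete. \qed

\end{document}
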